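\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\WW}{\mathbb W}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Vin}{V^{\mathrm{in}}}
\newcommand{\Vout}{V^{\mathrm{out}}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\curl}{curl}

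\title[Yang--Mills--Higgs equations on an unknown spacetime]
{Inverse problem for Yang--Mills--Higgs equations\\ on an unknown spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that active measurements of Yang--Mills--Higgs fields near a world line determine the globally hyperbolic spacetime that carries the fields. In the chronological diamond of the world line we recover the topology, the differentiable structure and the conformal class. We also recover the principal bundle and its connection, modulo the central subgroup that acts trivially on the fields, as well as the Higgs field and the Higgs potential near the background value. Pure Yang--Mills theory with a semisimple group is included. For a massive, conformally coupled Higgs field the metric itself is determined. Nothing is assumed about caustics, topology or the size of the background. Earlier results for these equations concern the trivial bundle over Minkowski space. The proof uses collisions of three almost parallel waves as sources in the inaccessible region.
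\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A non-abelian gauge field interacts with itself. We show that an observer can exploit this to chart an unknown spacetime, together with the gauge and Higgs fields on it, while acting and measuring only in a thin neighbourhood of a world line. The underlying idea comes from the work of Kurylev, Lassas, Oksanen and Uhlmann on the Einstein-scalar field equations \cite{KLOU}, see also \cite{KLU}. A mixed derivative of the measurements with respect to the strengths of several sources isolates the wave created where the incoming waves collide. The collision then serves as a source inside the inaccessible region.

For Yang--Mills fields this idea has so far been carried out on the trivial bundle over Minkowski space \cite{CLOP2,CLOP3,CLOP4}, where the observer knows in advance where the waves collide. On an unknown spacetime the collision points must be found from the data, rays may refocus and meet many times, and the bundle need not be trivial. Moreover, charge conservation constrains the sources, and the quadratic terms contain derivatives and have a null structure. It is therefore not evident that a given collision produces any signal.

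We turn to the precise setting. Let $G$ be a compact connected Lie group, and fix an invariant inner product on its Lie algebra $\g$. Let $W$ be a finite dimensional real orthogonal representation of $G$ without non-zero invariant vectors. The case $W=0$ is allowed. We write
\[
\WW=\g\oplus W,\qquad Z=\text{the kernel of the action of $G$ on $\WW$}.
\]
The subgroup $Z$ is central. Our standing assumption is that $Z\neq G$, that is, either $G$ is non-abelian or $W\ne0$. In the excluded case the equations below are the linear Maxwell equations.

Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $1+3$, let $P\to M$ be a principal $G$-bundle, and put $E=P\times_GW$. Let $\V\in C^\infty(M\times W)$ be $G$-invariant in the second variable. For a connection $B$ on $P$ and a section $\Psi$ of $E$, consider the Lagrangian
\begin{equation}\label{lagr}
\mathcal L(B,\Psi)=\tfrac12|F_B|^2+\tfrac12|d_B\Psi|^2+\V(x,\Psi).
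\end{equation}
Its Euler--Lagrange equations are the Yang--Mills--Higgs equations
\begin{equation}\label{ymh}
\Y(B,\Psi):=d_B^*F_B+\m(d_B\Psi,\Psi)=0,\qquad
\HH(B,\Psi):=d_B^*d_B\Psi+\nabla_w\V(x,\Psi)=0,
\end{equation}
where the bilinear map $\m:\WW\times\WW\to\g$ is defined by
\[
\pair{\m(Y,Y'),X}=\pair{Y,XY'},\qquad X\in\g .
\]
A \emph{background} is a tuple $(M,g,P,\V,A,\Phi)$ in which $(A,\Phi)$ is a smooth solution of \eqref{ymh}. We write $\bar P=P/Z$, and $\bar A$ for the connection induced on $\bar P$. The bundles $\ad P$ and $E$ are associated to $\bar P$ as well.

The observer occupies an embedded cylinder $[-1,2]\times\overline Q\subset M$, where $Q\subset\R^3$ is an open ball centred at the origin. The curves $\mu_a(s)=(s,a)$ are assumed to be future pointing and timelike. We set
\[
\mu=\mu_0,\quad p^-=\mu(0),\quad p^+=\mu(1),\quad V=(-1,2)\times Q,
\]
and require that the bottom $\{s=-1\}$ does not meet $J^+(p^-)$ and that the top $\{s=2\}$ does not meet $J^-(p^+)$. Every compact timelike curve has arbitrarily thin cylinders of this kind around it. The measurements are modelled by the data set
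\begin{equation}\label{data}
\begin{split}
\mathcal D=\{(B,\Psi)|_V;\ &\text{$(B,\Psi)$ is smooth in $V\cup I^-(p^+)$ and solves \eqref{ymh} in $I^-(p^+)\setminus V$,}\\
&\text{$(B,\Psi)=(A,\Phi)$ outside $J^+(K)$ for some compact $K\subset I^+(p^-)$}\}.
\end{split}
\end{equation}
Thus the observer drives the fields by sources in $V$ and records them in $V$. The region that can be reached and then seen is the chronological diamond
\[
\D=I^+(p^-)\cap I^-(p^+).
\]

\begin{theorem}\label{main}
Let $(M_i,g_i,P_i,\V_i,A_i,\Phi_i)$, $i=1,2$, be two backgrounds with observation cylinders. Suppose that the cylinders, and the bundles over them, are identified so that $g_i$, $\V_i$, $A_i$ and $\Phi_i$ do not depend on $i$ in $V$. If $\mathcal D_1=\mathcal D_2$, then there are a diffeomorphism $\Xi:\D_1\to\D_2$, a smooth function $\Omega>0$ on $\D_1$, and a bundle isomorphism $R:\bar P_1|_{\D_1}\to\bar P_2|_{\D_2}$ covering $\Xi$, such that
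\[
\Xi^*g_2=\Omega^2g_1,\qquad R^*\bar A_2=\bar A_1,\qquad \Omega\,R^*\Phi_2=\Phi_1 .
\]
Near $\mu((0,1))$ the maps $\Xi$ and $R$ are the identity and $\Omega=1$. Moreover, for every $x\in\D_1$ the function
\begin{equation}\label{potdiff}
w\mapsto \V_1(x,w)-\Omega^4\,\V_2(\Xi(x),w/\Omega)-\frac{\Box_{g_1}\Omega}{2\Omega}\,|w|^2
\end{equation}
is constant in a neighbourhood of $\Phi_1(x)$.
\end{theorem}

Taking $W=0$ solves the problem for the pure Yang--Mills equations.

\begin{corollary}\label{cor_ym}
Let $G$ be non-trivial and semisimple. Then the data set of the equation $d_B^*F_B=0$ determines the diamond $\D$ up to a conformal diffeomorphism, and the bundle $P/Z(G)$ over $\D$ with its connection up to an isomorphism. If $\D$ is simply connected, it determines $(P,A)$ over $\D$ up to an isomorphism.
\end{corollary}

A mass scale fixes the conformal factor.

\begin{corollary}\label{cor_iso}
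In Theorem \ref{main}, suppose that $W\ne0$ and that
\[
\V_i(x,w)=\tfrac1{12}\scal_{g_i}(x)|w|^2+\tfrac\lambda4(|w|^2-v^2)^2
\]
for some non-zero constants $\lambda$ and $v$. Then $\Xi$ is an isometry and $R^*\Phi_2=\Phi_1$.
\end{corollary}

\begin{remark}
The data involve the background only in $\D\cup V$, so the diamond is the optimal region. The ambiguities in Theorem \ref{main} come from symmetries of the problem. The conformal change encoded in \eqref{potdiff} preserves the equations, see Section \ref{sec_fields}. Twisting $P$ by a flat $Z$-bundle changes neither $\ad P$, nor $E$, nor the equations, and such a twist is trivial over $V$.
\end{remark}

\begin{remark}
The bosonic sector of the Standard Model, with $G=SU(3)\times SU(2)\times U(1)$ and $W=\mathbb C^2$, is covered, and there $Z$ is finite. The argument of \cite{CLOP3} for the Higgs field uses sources with values in the centre of $\g$. We need no centre, so for example $G=SU(2)$ with an adjoint Higgs field is covered as well.
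\end{remark}

\begin{remark}
The metric is unknown, but it does not react to the sources, and we do not treat fermions. If $\dim Z>0$, the corresponding part of $A$ is a decoupled Maxwell field. We make no claim about that part, which in Minkowski space is recovered in \cite{CLOP2}.
\end{remark}

\subsection{Notations and definitions}

The signature is $(-,+,+,+)$. We identify vectors and covectors by means of $g$ and write $\xi\cdot\eta$ for their product. The symbol $\nabla$ denotes the Levi-Civita connection coupled to the gauge connection at hand, $\Box=\nabla^\nu\nabla_\nu$, and $d_B^*$ is the formal adjoint of $d_B$. Inner products are extended bilinearly to complexifications. We write $x\le y$ if $y\in J^+(x)$, $x<y$ if in addition $x\neq y$, and $x\ll y$ if $y\in I^+(x)$.

A \emph{forward ray} is the part $\sigma\ge0$ of a maximal future pointing null geodesic $\sigma\mapsto\gamma(\sigma)$, and a \emph{backward ray} is the part $\sigma\le0$. In both cases we say that the ray starts at $\gamma(0)$. Estimates $O(h^\infty)$ for sections hold with all derivatives as $h\to0+$.

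\subsection{Earlier results}

The linearization of \eqref{ymh} has general time-dependent coefficients. For such equations the sharp unique continuation property used in the Boundary Control method fails \cite{Alinhac}. The papers \cite{KLU,KLOU} showed that non-linearity can replace it, and determined the conformal class of a diamond for a semilinear wave equation and for the Einstein-scalar field equations. Further determinations of a metric concern the Einstein--Maxwell equations \cite{LUW}, scalar equations with quadratic derivative terms \cite{WZ}, disjoint sources and receivers \cite{FLO}, and the compressible Euler equations \cite{UYZ}. Recent results on the recovery of the non-linear term include \cite{CLZ,Nathe}.

The closest work is that of Chen, Lassas, Oksanen and Paternain. They recover a connection from a cubic model equation in \cite{CLOP1}, a Yang--Mills field in \cite{CLOP2}, a Yang--Mills--Higgs field in \cite{CLOP3}, and the fields of the Standard Model, including fermions, in \cite{CLOP4}. In all four papers the spacetime is Minkowski space. Oksanen and Zhang \cite{OZ} extend the result for the cubic model equation to a given globally hyperbolic spacetime. We know of no earlier result for the Yang--Mills equations themselves on a curved spacetime, whether known or unknown.

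Several devices below are borrowed. The data set \eqref{data} and the use of the temporal gauge are modelled on \cite{CLOP2}. Almost parallel incoming rays and parallel transport along broken rays appear in \cite{CLOP1}. Testing a threefold interaction against a backward Gaussian beam is done in \cite{FO,FLO}. Observation times are used as coordinates in \cite{KLU}. The coefficient in Section \ref{sec_amp} is a tree level scattering amplitude, and the argument for its gauge invariance is familiar in physics, cf.\ \cite{BB,RS}.

\section{Outline of the proof}

In the temporal gauge the spatial part of the current can be prescribed freely, and the charge that it creates stays in the cylinder. This turns the data set into a response operator for a hyperbolic system (Section \ref{sec_sol}).

We send three high frequency waves along almost parallel rays, and test the third mixed derivative of the response against a wave on a fourth ray. The result is negligible unless the four rays have a common point. At a common point with balanced frequencies, the four rays are tangent to a three dimensional subspace. We polarize the gauge waves orthogonally to that subspace, so that they behave as scalar fields with values in $\g$. As the incoming rays merge, the leading coefficient of the signal tends to
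\[
-6\pair{[X,X_3],[X,X_4]}+2\pair{Xw_3,Xw_4}.
\]
Here $X\in\g$ is the polarization of the first two waves, and $(X_3,w_3),(X_4,w_4)\in\WW$ are those of the other two (Section \ref{sec_int}). The limit does not depend on the outgoing direction, and it is not identically zero because $Z\ne G$.

Consequently the first meeting point of two nearby rays is visible from $V$, whatever caustics they have passed. Its chronological future in $V$ is then the same in both spacetimes. This gives the map $\Xi$ (Section \ref{sec_los}).

Once the conformal class is known, the same coefficient compares parallel transport along broken rays, and this gives $R$. That step works equally well for perturbed backgrounds. Hence we know the connection in $\D$, and with it the current of the Higgs field, for all small sources. The response of this current to one high frequency Higgs wave reveals $\Phi$ (Section \ref{sec_fields}).

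\section{Construction of high frequency solutions}\label{sec_sol}

\subsection{The equations as a hyperbolic system}\label{sec_hyp}

Let $(N,g)$ be a globally hyperbolic spacetime with $P$ and $\V$ as above. Let $(B,\Psi)$ be any smooth pair on $N$, not necessarily a solution. Fix a future pointing timelike vector field $T$, and let $\pi$ be the orthogonal projection onto $T^\perp\subset T^*N$. For sections $u=(b,\phi)$ of the bundle $\mathcal T=(T^\perp\otimes\ad P)\oplus E$ we define
\[
\PP(u)=(\pi\Y,\HH)(B+b,\Psi+\phi).
\]
This is the Euler--Lagrange operator of \eqref{lagr} restricted to perturbations with $b(T)=0$. We denote its first three derivatives at $u=0$ by $L$, $\PP''$ and $\PP'''$. The operator $L$ is formally symmetric, $\PP''$ has order one, and $\PP'''$ has order zero. Up to terms of order zero,
\begin{equation}\label{Lform}
L(b,\phi)=\Big(\pi\big(-\Box b+d_B\nabla^\nu b_\nu+\m(d_B\phi,\Psi)\big),\ -\Box\phi-(\nabla^\nu b_\nu)\Psi\Big).
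\end{equation}
Its principal symbol is
\[
p(\zeta)(b,\phi)=\big((\zeta\cdot\zeta)b-(\zeta\cdot b)\pi\zeta,\ (\zeta\cdot\zeta)\phi\big).
\]
It acts as $\zeta\cdot\zeta$ on the subspace $\zeta\cdot b=0$, and as $\zeta(T)^2/g(T,T)$ on $\pi\zeta\otimes\ad P$. For real $\zeta$ it follows that
\begin{equation}\label{ell}
\text{$p(\zeta)$ is invertible if $\zeta\cdot\zeta\ne0$ and $\zeta(T)\ne0$.}
\end{equation}
The next lemma is proved in Appendix A.

\begin{lemma}\label{lem_wp}
Let $K,K'\subset N$ be compact.
\begin{itemize}
\item[(i)] If $f$ is smooth and supported in $J^+(K)$, then $Lu=f$ has a unique smooth solution supported in $J^+(K)$. This retarded solution is supported in $J^+(\supp f)$. Each $C^m(K')$-norm of $u$ is bounded by some $C^{m'}$-norm of $f$ on any given compact neighbourhood of $J^+(K)\cap J^-(K')$. The time reversed statements hold for the advanced solution.
\item[(ii)] The equation $\PP(u)=f$ has at most one smooth solution supported in $J^+(K)$.
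\item[(iii)] Suppose that $\PP(0)=0$. There are $m$ and $r>0$ such that, for smooth $f$ with $\supp f\subset K$ and $\|f\|_{C^m}<r$, the equation $\PP(u)=f$ has a smooth solution in $I^-(K')$ supported in $J^+(\supp f)$. It depends smoothly on $f$ in finite dimensional families.
\end{itemize}
\end{lemma}

\subsection{From the data set to a response operator}

Consider the two backgrounds in Theorem \ref{main}. Extend $\partial_s$ from the closed cylinder to a future pointing timelike vector field $T_i$ on $M_i$. With subscripts indicating the spacetime, put
\[
\Vout=V\cap I_1^-(p^+)\cap I_2^-(p^+),\qquad \Vin=V\cap\D_1\cap\D_2 .
\]
Both sets are open and contain $\mu((0,1))$, and $\Vin\subset\Vout$. We call $f\in C_0^\infty(\Vin;\mathcal T)$ \emph{small} if it satisfies the bound in Lemma \ref{lem_wp}(iii) for both backgrounds, with $K=K'=\overline V$. The resulting fields on $I_i^-(V)$ are denoted by $(B_i^f,\Psi_i^f)=(A_i,\Phi_i)+u_i^f$.

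\begin{lemma}\label{lem_data}
Let $f$ be small. Then $(B_i^f,\Psi_i^f)$ solves the full system \eqref{ymh} at each point whose backward integral curve of $T_i$ avoids $\supp f$. If $\mathcal D_1=\mathcal D_2$, then $u_1^f=u_2^f$ in $\Vout$.
\end{lemma}

\begin{proof}
Gauge invariance of \eqref{lagr} gives the identity $d_B^*\Y=\m(\HH,\Psi)$ for every pair. Outside $\supp f$ we have $\HH=0$ and $\Y=T\otimes\kappa$ for a section $\kappa$ of $\ad P$. Hence $\nabla_T\kappa+(\operatorname{div}T)\kappa=0$ there. Every backward integral curve of $T$ leaves $J^+(\supp f)$, and $\kappa=0$ outside that set. This proves the first claim.

An integral curve issuing from $\supp f$ stays in $V$ until it reaches the top, and from then on it is outside $J^-(p^+)$. Thus $(B_1^f,\Psi_1^f)|_V\in\mathcal D_1=\mathcal D_2$. Let $(B,\Psi)$ be an extension of this pair to $V\cup I_2^-(p^+)$ as in \eqref{data}, with the compact set $K\subset I_2^+(p^-)$.

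Solving an ordinary differential equation along $T_2$, we find a smooth gauge transformation on $I_2^-(p^+)$ that is the identity outside $J_2^+(K)$ and achieves $(B-A_2)(T_2)=0$. This condition already holds in $V$, and the backward integral curves from $V$ run inside $V$ to the bottom, which is outside $J_2^+(K)$. So the transformation is the identity in $V\cap I_2^-(p^+)$. The transformed pair therefore solves $\PP(u)=f$ for the second background in all of $I_2^-(p^+)$. By Lemma \ref{lem_wp}(ii) it equals $(B_2^f,\Psi_2^f)$.
\end{proof}

\subsection{Gaussian beams}

We return to the setting of Section \ref{sec_hyp}. Let $\gamma$ be a forward ray. A \emph{frequency} along $\gamma$ is a non-zero constant real multiple $\zeta$ of $\dot\gamma$. A \emph{polarization} is a triple $(e,X,w)$ of parallel sections along $\gamma$ of $\zeta^\perp/\R\zeta$, $\ad P$ and $E$. We write $e_T$ for the representative of $e$ that annihilates $T$.

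Near any compact segment of the geodesic there is a smooth complex function $\theta$ such that
\begin{equation}\label{phase}
\theta=0\ \text{ and }\ d\theta=\zeta\ \text{ on }\gamma,\qquad
\operatorname{Im}\theta\ge c\operatorname{dist}(\cdot,\gamma)^2,\quad c>0,
\end{equation}
and $d\theta\cdot d\theta$ vanishes to infinite order on $\gamma$. Its Taylor series along $\gamma$ is obtained from that at $\gamma(0)$ by solving ordinary differential equations. This classical construction is valid through conjugate points, see \cite{Ralston,FO}. Let $\alpha$ be the nowhere vanishing solution of $2\nabla_\zeta\alpha+(\Box\theta)\alpha=0$ along $\gamma$ that equals $1$ at $\gamma(0)$.

\begin{lemma}\label{lem_beam}
Let $K\subset N$ be compact. There are sources $f_h$, supported in an arbitrarily small neighbourhood of $\gamma(0)$, whose retarded solutions satisfy
\[
u=e^{i\theta/h}a+O(h^\infty)\quad\text{near }K,\qquad a\sim\sum_{k\ge0}h^ka_k .
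\]
Here $a$ is supported in an arbitrarily thin neighbourhood of $\gamma$, and $a_0=\alpha\,(e_T\otimes X,w)$ on $\gamma\cap K$. If two systems and their initial data at $\gamma(0)$ agree near $\gamma(0)$, the same sources serve for both. The analogous statements hold for backward rays and advanced solutions.
\end{lemma}

\begin{proof}
We work along a compact segment that begins slightly before $\gamma(0)$ and ends outside $J^-(K)$. Write
\[
e^{-i\theta/h}Le^{i\theta/h}=h^{-2}p(d\theta)+h^{-1}L_1+L.
\]
Near $\gamma$ the complexification of $\mathcal T$ is the orthogonal sum of $\mathcal N=\{d\theta\cdot b=0\}$ and $\mathcal N'=\pi d\theta\otimes\ad P$. The map $p(d\theta)$ is invertible on $\mathcal N'$, and on $\mathcal N$ it vanishes to infinite order along $\gamma$. Let $\Pi$ be the projection onto $\mathcal N$. For a section $a$ of $\mathcal N$, formula \eqref{Lform} gives
\begin{equation}\label{transport}
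\Pi L_1a=-i\,\Pi\big(2\nabla_{d\theta}a+(\Box\theta)a\big).
\end{equation}
Indeed, each of the remaining terms either contains the factor $d\theta\cdot b=0$ or lies in $\mathcal N'$.

We solve $p(d\theta)a_{k+1}+L_1a_k+La_{k-1}=0$ for $k\ge-1$, to infinite order on $\gamma$, with $a_{-2}=a_{-1}=0$. The $\mathcal N'$-component of the equation determines that of $a_{k+1}$ algebraically. The $\mathcal N$-component is a transport equation for $\Pi a_k$ with the operator \eqref{transport}. As $d\theta$ is tangent to $\gamma$, it reduces to linear ordinary differential equations for the transversal Taylor coefficients. The section $\alpha\,(e_T\otimes X,w)$ solves the first of these, because $\nabla_\zeta e_T$ is a multiple of $\zeta$.

Borel summation and a transversal cut-off yield $\tilde u=e^{i\theta/h}a$. By \eqref{phase}, $L\tilde u=O(h^\infty)$. Let $\chi$ be a smooth function on the tube that rises from $0$ to $1$ just before $\gamma(0)$, and put $f_h=[L,\chi]\tilde u$. Then $L(\chi\tilde u)=f_h+O(h^\infty)$ near $J^-(K)$, and Lemma \ref{lem_wp}(i) gives the claim. All the choices that enter $f_h$ are made near $\gamma(0)$.
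\end{proof}

\section{Interaction of high frequency solutions}\label{sec_int}

\subsection{Threefold linearization}

Let $f_1,\dots,f_4$ be compactly supported sections of $\mathcal T$. Let $u_1,u_2,u_3$ be the retarded solutions of $Lu_j=f_j$, and let $u_4$ be the advanced solution of $Lu_4=f_4$. Define $u_{jk}$ as the retarded solution of
\begin{equation}\label{ujk}
Lu_{jk}=-\PP''(u_j,u_k).
\end{equation}
In what follows, $\sum'$ is the sum over $(j,k,l)=(1,2,3),(1,3,2),(2,3,1)$. We set
\begin{equation}\label{Lambda}
\Lambda=-\int_N\Big\langle u_4,\ \PP'''(u_1,u_2,u_3)+\sum\nolimits'\PP''(u_{jk},u_l)\Big\rangle\,dV_g .
\end{equation}
The integrand has compact support.

\begin{lemma}\label{lem_Lambda}
Suppose that $\mathcal D_1=\mathcal D_2$ and that $f$ is small. Let $f_1,f_2,f_3$ be supported in $\Vin$ and $f_4$ in $\Vout$. Then the quantities \eqref{Lambda} formed at $(B_1^f,\Psi_1^f)$ and at $(B_2^f,\Psi_2^f)$ are equal.
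\end{lemma}

\begin{proof}
By multilinearity we may take the sources real. Let $u_{123}$ be the derivative $\partial_{\epsilon_1}\partial_{\epsilon_2}\partial_{\epsilon_3}$ at $\epsilon=0$ of the solution with the source $f+\sum_{j\le3}\epsilon_jf_j$. Differentiating the equation gives
\[
Lu_{123}=-\PP'''(u_1,u_2,u_3)-\sum\nolimits'\PP''(u_{jk},u_l).
\]
Since $L$ is symmetric, $\Lambda=\int\pair{f_4,u_{123}}\,dV_g$. By Lemma \ref{lem_data} this is the same for both backgrounds.
\end{proof}

\subsection{Asymptotics of the interaction}

Let $\gamma_1,\gamma_2,\gamma_3$ be forward rays, and let $\gamma_4$ be a backward ray starting at $y$. Equip them with frequencies $\zeta_k$ and polarizations $(e_k,X_k,w_k)$, and let $f_k$ be the sources of Lemma \ref{lem_beam}. We impose the non-resonance condition
\begin{itemize}
\item[(NR)] The rays $\gamma_1,\gamma_2,\gamma_3$ lie on distinct geodesics, and $(\zeta_j+\zeta_k)(T)\ne0$ at each point of $\gamma_j\cap\gamma_k\cap J^-(y)$, $1\le j<k\le3$.
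\end{itemize}
We write $Y_k=(X_k,w_k)$, $\sigma_{jk}=\zeta_j\cdot\zeta_k$ and $\m_{jk}=\m(Y_j,Y_k)$.

\begin{proposition}\label{prop_int}
Suppose that (NR) holds and that the beams are thin enough.
\begin{itemize}
\item[(i)] If the four rays have no common point, then $\Lambda=O(h^\infty)$.
\item[(ii)] Suppose that they have exactly one common point $x$, and that $\sum_k\zeta_k=0$ at $x$. Suppose also that $w_1=w_2=0$, and that every $e_k$ is represented at $x$ by the same unit covector $e$, orthogonal to all of $\zeta_1,\dots,\zeta_4$. Then
\[
\Lambda=c\,h^2\big(\A+O(h)\big),
\]
where $c\ne0$ depends only on the metric and the phases, and where, at $x$,
\begin{equation}\label{amp}
\begin{split}
\A(Y_1,\dots,Y_4)={}&\frac{\sigma_{13}-\sigma_{23}}{\sigma_{12}}\pair{\m_{12},\m_{34}}
+\frac{\sigma_{12}-\sigma_{23}}{\sigma_{13}}\pair{\m_{13},\m_{24}}
+\frac{\sigma_{12}-\sigma_{13}}{\sigma_{23}}\pair{\m_{23},\m_{14}}\\
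&+\pair{X_1w_3,X_2w_4}+\pair{X_2w_3,X_1w_4}.
\end{split}
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Distinct null geodesics meet transversally, and the sum of two non-proportional null covectors is not null. So for $j<k\le3$ the set $\gamma_j\cap\gamma_k\cap J^-(y)$ is finite, and by \eqref{ell} the map $p(d\theta_j+d\theta_k)$ is invertible near it.

For thin beams, the right-hand side of \eqref{ujk} has the form $h^{-1}e^{i(\theta_j+\theta_k)/h}r+O(h^\infty)$ in a neighbourhood of $J^-(y)$. Here $r$ has an expansion in powers of $h$ and is supported near that finite set. Inverting $p(d\theta_j+d\theta_k)$ order by order, and applying Lemma \ref{lem_wp}(i) to the remainder, we get
\[
u_{jk}=h\,e^{i(\theta_j+\theta_k)/h}a_{jk}+O(h^\infty)
\]
near $J^-(\supp f_4)$. The amplitude $a_{jk}$ has an expansion in powers of $h$ and the same support property. Hence
\[
\Lambda=-\int e^{i\theta/h}q\,dV_g+O(h^\infty),\qquad \theta=\theta_1+\dots+\theta_4,\quad q\sim q_0+hq_1+\cdots,
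\]
where $q$ is supported in a small neighbourhood of the set of common points of the four rays. This proves (i).

In case (ii), $\theta(x)=0$ and $d\theta(x)=0$. The imaginary part of the Hessian of $\theta$ at $x$ is positive definite, by \eqref{phase} and the transversality of $\gamma_1$ and $\gamma_2$. The stationary phase formula \cite[Th.\ 7.7.5]{H} gives $\Lambda=c'h^2(q_0(x)+O(h))$ with $c'\ne0$. It remains to show that $q_0(x)=\A\prod_k\alpha_k(x)$, which we do next.
\end{proof}

\subsection{The leading coefficient}\label{sec_amp}

The number $q_0(x)$ involves only the principal parts of $L$, $\PP''$ and $\PP'''$ at $x$. These agree with the principal parts, at the zero field, for the Lagrangian $\mathcal L_0$ obtained by putting $\V=0$ in \eqref{lagr} on the Minkowski space $T_xN$. The one exception is the fourth derivative of $\V$ in $\PP'''$, and it does not contribute because $w_1=0$.

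Let $S_n$ be the $n$-th derivative of $\mathcal L_0$ at the zero field. On plane waves whose frequencies add up to zero, $S_n$ is a constant and we may integrate by parts in it. Therefore $q_0(x)/\prod_k\alpha_k(x)$ equals
\begin{equation}\label{tree}
S_4(U_1,U_2,U_3,U_4)+\sum\nolimits'S_3(U_{jk},U_l,U_4).
\end{equation}
Here $U_k$ is the plane wave with frequency $\zeta_k$ and amplitude $((e_k)_T\otimes X_k,w_k)$, and $U_{jk}$ is the unique plane wave with frequency $\zeta_j+\zeta_k$ that solves the flat version of \eqref{ujk} in the temporal gauge.

We first show that \eqref{tree} can be computed in any gauge. Take commuting parameters with $\epsilon_k^2=0$, and consider fields
\[
\mathbf U=\sum_{\emptyset\ne I\subset\{1,2,3,4\}}\epsilon_IU_I,\qquad \epsilon_I=\prod_{k\in I}\epsilon_k,
\]
where $U_I$ is a plane wave with frequency $\zeta_I=\sum_{k\in I}\zeta_k$. Suppose that $\mathbf U$ solves the full Euler--Lagrange equations of $\mathcal L_0$ at the orders $|I|\le2$. Then \eqref{tree} is the coefficient of $\epsilon_1\epsilon_2\epsilon_3\epsilon_4$ in $\mathcal L_0(\mathbf U)$. Indeed, the terms $S_2(U_{\{k\}^c},U_k)$ vanish by the equations of order one, and the sums $S_2(U_{jk},U_{l4})+S_3(U_j,U_k,U_{l4})$ vanish by those of order two.

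A gauge transformation $\exp(\sum_{1\le|I|\le2}\epsilon_I\chi_I)$, with $\chi_I$ a plane wave of frequency $\zeta_I$, preserves this class of fields and preserves $\mathcal L_0(\mathbf U)$. We have $\zeta_I(T)\ne0$ for $|I|=1,2$, by (NR) and the identity $\zeta_l+\zeta_4=-\zeta_j-\zeta_k$. Hence the $\chi_I$ can be chosen successively to put $\mathbf U$ in the temporal gauge at these orders. It is thus enough to evaluate \eqref{tree} on any such $\mathbf U$ whose first order amplitudes are $(e\otimes X_k,w_k)$.

The covectors $\zeta_k$ span the three dimensional Lorentzian subspace $e^\perp$. For fields that are constant in the direction of $e$, write the connection as $b'+e\otimes X$ with $b'\perp e$, and put $Y=(X,\Psi)$. Then
\[
\mathcal L_0=\tfrac12|F_{b'}|^2+\tfrac12|d_{b'}Y|^2+\tfrac12|X\Psi|^2 .
\]
At first order $b'=0$. The only cubic term containing $Y$ is $\pair{dY,b'Y}$. So the pair $j,k$ produces no source for $Y$, and for $b'$ it produces the current with amplitude
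\[
J_{jk}=i(\zeta_j-\zeta_k)\otimes\m_{jk}.
\]
This current is orthogonal to $\zeta_j+\zeta_k$. The equations of order two are therefore solved by $Y_{jk}=0$ and $b'_{jk}=-J_{jk}/(2\sigma_{jk})$, and
\[
S_3(U_{jk},U_l,U_4)=\pair{b'_{jk},J_{l4}}
=\frac{(\zeta_j-\zeta_k)\cdot(\zeta_l-\zeta_4)}{2\sigma_{jk}}\pair{\m_{jk},\m_{l4}}.
\]
Since $\sigma_{34}=\sigma_{12}$, $\sigma_{24}=\sigma_{13}$ and $\sigma_{14}=\sigma_{23}$, these three terms form the first line of \eqref{amp}. The second line is $S_4(U_1,\dots,U_4)$, which comes from $\frac12|X\Psi|^2$. This completes the proof of Proposition \ref{prop_int}.

We shall use \eqref{amp} in the limit
\begin{equation}\label{ratios}
\sigma_{13}/\sigma_{12}\to-\tfrac12,\qquad\sigma_{23}/\sigma_{12}\to-\tfrac12 .
\end{equation}
The three fractions in \eqref{amp} then tend to $0$, $-3$ and $-3$. Denote the limiting form by $\A_\infty$. For $X\in\g$ we have $\m(X,Y_k)=[X_k,X]$, and hence
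\begin{equation}\label{amplim}
\A_\infty(X,X,Y_3,Y_4)=-6\pair{[X,X_3],[X,X_4]}+2\pair{Xw_3,Xw_4}.
\end{equation}
As $G$ is connected and $Z\ne G$, there are $X\in\g$ and an element $Y$ of $\g$ or of $W$ with $XY\ne0$. For these, $\A_\infty(X,X,Y,Y)\neq0$.

\section{Construction of light observation sets}\label{sec_los}

From now on the hypotheses of Theorem \ref{main} are in force.

\subsection{Facts from Lorentzian geometry}

We use the following properties of globally hyperbolic spacetimes, together with their time reversals. See \cite[Ch.\ 10 and 14]{ON}, and \cite[9.33]{BEE} for the last assertion of (C3).
\begin{itemize}
\item[(C1)] The relation $\le$ is closed and $\ll$ is open. The set $J^+(x)$ is the closure of $I^+(x)$, and $I^+(x)$ is its interior. Every point has arbitrarily small causally convex neighbourhoods. A future inextendible causal curve is injective and eventually leaves any compact set.
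\item[(C2)] If a causal curve from $x$ to $y$ is not an unbroken null geodesic, up to parametrization, then $x\ll y$. We call a null geodesic segment \emph{optimal} if its end points are not related by $\ll$.
\item[(C3)] Let $\xi\in T_xM$ be null, and suppose that $\exp_x(\sigma\xi)$, $0\le\sigma\le\sigma_0$, is optimal for some $\sigma_0>1$. Then $\exp_x$ is a local diffeomorphism near $\xi$, and the hypothesis holds for all null vectors in $TM$ close to $\xi$.
\end{itemize}

For $x\in J_i^+(p^-)\cap I_i^-(p^+)$ we define the observed future and the observation times by
\[
\F_i(x)=I_i^+(x)\cap\Vout,\qquad t_a^i(x)=\inf\{s;\ x\le\mu_a(s)\}.
\]
We have $t_a^i(x)>-1$. By (C1), and because $\mu_a$ is timelike, $t^i_a(x)$ is continuous in $(x,a)$ where it is less than $2$. If $\mu_a(s)\in\F_i(x)$, then $\mu_a(t_a^i(x))$ belongs to $\Vout$ and to $J_i^+(x)\setminus I_i^+(x)$. These points form the boundary $\mathcal E_i(x)$ of $\F_i(x)$ in $\Vout$, the earliest light observation set of $x$. It meets every $\mu_a$ with $a$ close to $0$. On the other hand, a geodesic meets $\mu_a$ only for $a$ in a set of measure zero. In particular $\mathcal E_i(x)$ is not covered by finitely many geodesics.

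An \emph{incoming segment} for $x\in\D_i$ is a null geodesic segment from a point $z\in\Vin$ to $x\ne z$ that remains optimal when it is prolonged slightly to the past of $z$. Such a segment always exists. If $x\notin\mu$, take an optimal segment to $x$ from the last point of $\mu$ in $J_i^-(x)$, and shorten it slightly at its start. If $x\in\mu$, take any short null segment ending at $x$. By (C3), being an incoming segment is stable under small perturbations of $x$ and of the tangent vector at $x$.

\subsection{Detecting the first meeting point of two rays}

For a future pointing null vector $v$ based in $\Vin$, let $\gamma_v^i$ be the forward ray in $M_i$ with initial velocity $v$.

\begin{lemma}\label{lem_transfer}
Let $\{i,i'\}=\{1,2\}$ and let $v_n\to v$. Suppose that $\gamma_v^i$ and $\gamma_{v_n}^i$ lie on distinct geodesics and meet for the first time at $x_n$. Let $y_n\in\mathcal E_i(x_n)$, and suppose that $y_n\to y\in\Vout\setminus\gamma_v^i$. Then, for large $n$, the rays $\gamma_v^{i'}$ and $\gamma_{v_n}^{i'}$ meet at a point of $J_{i'}^-(y_n)$.
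\end{lemma}

\begin{proof}
We may pass to subsequences. We begin with two observations on a pair of rays whose initial velocities tend to $v$. They hold in both spacetimes.

First, the tangent vectors of the two rays at any meeting point in $J^-(p^+)$ differ by $o(1)$. Indeed, choose $\sigma_0$ with $\gamma_v(\sigma_0)\notin J^-(p^+)$. Both rays converge in $C^1([0,\sigma_0])$ to the injective curve $\gamma_v$, and they are outside $J^-(p^+)$ after $\sigma_0$. Second, if the two rays lie on one geodesic, then the segment between their starting points is contained in a small causally convex subset of $V$. For large $n$ they therefore lie on one geodesic in $M_1$ if and only if they do so in $M_2$.

Now work in $M_i$. For large $n$ we have $y_n\notin\gamma_v$, so there is a non-trivial optimal segment $\beta_n$ from $x_n$ to $y_n$. We may assume that $x_n\to x\in\gamma_v$ and that the normalized initial tangents $\nu_n$ of $\beta_n$ converge to $\nu$. By (C1) the parameter lengths of the $\beta_n$ are bounded, so $y$ lies on the forward ray from $(x,\nu)$. Hence $\nu$ is not tangent to $\gamma_v$.

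Let $\xi_1$ and $\xi_2$ be the tangent vectors of $\gamma_v$ and $\gamma_{v_n}$ at $x_n$, and put
\[
\xi_4=\frac{\xi_1\cdot\xi_2}{(\xi_1+\xi_2)\cdot\nu_n}\,\nu_n,\qquad \xi_3=\xi_1+\xi_2-\xi_4,\qquad
(\zeta_1,\dots,\zeta_4)=(\xi_1,\xi_2,-\xi_3,-\xi_4).
\]
Then $\xi_3$ is null, $\xi_4\ne0$, and $\sum_k\zeta_k=0$. As $n\to\infty$ we have $\xi_2-\xi_1\to0$ and $\xi_4\to0$, so $\xi_3/2-\xi_1\to0$. The geodesic with tangent $\xi_3/2$ at $x_n$ thus contains a ray $\gamma_{v_n'}$ through $x_n$ with $v_n'\to v$. Furthermore
\[
\frac{\sigma_{13}}{\sigma_{12}}=-\frac{\xi_2\cdot\nu_n}{(\xi_1+\xi_2)\cdot\nu_n},\qquad
\frac{\sigma_{23}}{\sigma_{12}}=-\frac{\xi_1\cdot\nu_n}{(\xi_1+\xi_2)\cdot\nu_n},
\]
so \eqref{ratios} holds. In particular the three forward rays lie on distinct geodesics.

In each spacetime, take $\gamma_1=\gamma_v$, $\gamma_2=\gamma_{v_n}$ and $\gamma_3=\gamma_{v_n'}$, with the frequencies $\dot\gamma_1$, $\dot\gamma_2$ and $-2\dot\gamma_3$. Let $\gamma_4$ be the backward ray starting at $y_n$ in the direction of $\beta_n$. Its frequency at $y_n$ is chosen so that it equals $\zeta_4$ at $x_n$ in $M_i$. By the two observations, (NR) holds in both spacetimes for large $n$, since the sums $\zeta_j+\zeta_k$ at meeting points are close to $2\dot\gamma_v$ or to $-\dot\gamma_v$.

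In $M_i$ the only common point of the four rays is $x_n$. Any other one, $\tilde x$, would satisfy $x_n<\tilde x<y_n$. Following $\gamma_v$ from $x_n$ to $\tilde x$ and then $\beta_n$ to $y_n$, we would get $x_n\ll y_n$ by (C2).

Fix a large $n$. By \eqref{amplim} we can choose polarizations at $x_n$ as in Proposition \ref{prop_int}(ii) with $\A\ne0$, and transport them to the starting points of the rays. For the resulting sources, $\Lambda$ is not $O(h^\infty)$ in $M_i$. By Lemma \ref{lem_Lambda} with $f=0$, the same is true in $M_{i'}$. By Proposition \ref{prop_int}(i), the four rays have a common point in $M_{i'}$. It lies on $\gamma_4$, hence in $J_{i'}^-(y_n)$.
\end{proof}

\begin{proposition}\label{prop_future}
For each $x\in\D_1$ there is $x'\in\D_2$ with $\F_1(x)=\F_2(x')$. The same holds with the two spacetimes interchanged.
\end{proposition}

\begin{proof}
Let $v$ be the initial velocity of an incoming segment for $x$. Perturbing its direction at $x$, we obtain $v_n\to v$ such that $\gamma^1_{v_n}$ passes through $x$ and is not tangent to $\gamma_v^1$. The two rays meet first at $x$. Otherwise, switching from one to the other at an earlier meeting point would contradict, by (C2), the optimality of the prolonged segment.

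Apply Lemma \ref{lem_transfer} with $y_n=y$ a fixed point of $\mathcal E_1(x)\setminus\gamma_v^1$. It shows that $\gamma_v^2$ and $\gamma_{v_n}^2$ meet for large $n$, and that their first meeting point $x_n'$ satisfies $x_n'\le y$. After passing to a subsequence, $x_n'\to x'\in\gamma_v^2$. Then $x'\le y$, and so $x'\in\D_2$.

Let $a$ be such that $\mu_a$ meets neither $\gamma_v^1$ nor $\gamma_v^2$ in $V$. If $\mu_a(s)\in\F_1(x)$, the same argument with $y=\mu_a(t_a^1(x))$ gives $x'\le y$, and hence $\mu_a(s)\in\F_2(x')$. Conversely, let $\mu_a(s)\in\F_2(x')$. We apply the lemma with $i=2$ and
\[
y_n=\mu_a(t_a^2(x_n'))\to y=\mu_a(t_a^2(x')).
\]
It yields a meeting point of $\gamma^1_v$ and $\gamma^1_{v_n}$ in $J_1^-(y_n)$. As $x$ is the first one, $x\le y_n$. Thus $x\le y$ and $\mu_a(s)\in\F_1(x)$.

The values of $a$ just considered are dense. Each of the open sets $\F_1(x)$ and $\F_2(x')$ is therefore contained in the closure of the other, and by (C1) they coincide.
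\end{proof}

\subsection{The conformal diffeomorphism}

The next two results are in essence the geometric part of \cite{KLU}. We include short proofs adapted to our notation.

\begin{lemma}\label{lem_inj}
Suppose that $\F_i(x)=\F_j(x')$. Let $\beta$ be an optimal segment in $M_i$ from $x$ to a point $y\in\mathcal E_i(x)\setminus\{x\}$. Then a final piece of $\beta$ is also the final piece of an optimal segment in $M_j$ from $x'$ to $y$. If $i=j$, then $x=x'$.
\end{lemma}

\begin{proof}
Take $y'<y$ on $\beta$ so that the piece between $y'$ and $y$ lies in $\Vout$. Both points belong to $\mathcal E_i(x)=\mathcal E_j(x')$. Thus $x'\le y'$ in $M_j$, while $x'\ll y$ fails. The first claim follows from (C2).

Let $i=j$. Choose $y_1,y_2\in\mathcal E_i(x)\setminus\{x\}$ that are reached from $x$ along distinct geodesics. Both geodesics contain $x'$, before $y_1$ and $y_2$ respectively. If $x\ne x'$, follow the first geodesic from the earlier of $x,x'$ to the later one, and then the second geodesic to $y_2$. By (C2) we get $x\ll y_2$ or $x'\ll y_2$, a contradiction.
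\end{proof}

It follows that the relation $\F_2(\Xi(x))=\F_1(x)$ defines a bijection $\Xi:\D_1\to\D_2$.

\begin{proposition}\label{prop_conf}
The map $\Xi$ is a conformal diffeomorphism that preserves the time orientation. It is the identity on $\Vin$.
\end{proposition}

\begin{proof}
Let $x_n\to x$ in $\D_1$, and let $x''$ be a limit point of $\Xi(x_n)$ in the compact set $J_2^+(p^-)\cap J_2^-(p^+)$. By (C1), $\F_1(x)\subset J_2^+(x'')$, so $x''\ll p^+$, and likewise $\F_2(x'')\subset J_1^+(x)$. Hence $\F_2(x'')=\F_1(x)$, and $x''=\Xi(x)$ by Lemma \ref{lem_inj}. So $\Xi$ is continuous.

Fix $x\in\D_1$. Choose a point $\mu_{a_0}(s_0)$ in the interior of a common final piece as in Lemma \ref{lem_inj}, with $x'=\Xi(x)$. In $M_1$ it equals $\exp_x\xi_0$, where $\xi_0$ satisfies the hypothesis of (C3). The image under $\exp_x$ of the light cone near $\xi_0$ is a null hypersurface, and so it is transversal to the curves $\mu_a$. By the implicit function theorem and (C3), the function $t_a^1(\tilde x)$ is smooth near $(x,a_0)$ and
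\[
\mu_a(t_a^1(\tilde x))=\exp_{\tilde x}\xi(\tilde x,a),
\]
where $\xi(\tilde x,a)$ is smooth and null, and $a\mapsto\xi(x,a)$ is a local diffeomorphism into the light cone. By the first variation formula, $dt_a^1(x)$ is a non-zero multiple of $\xi(x,a)$. Thus the map that sends $a$ to the direction of $dt_a^1(x)$ is an open map into the sphere of null directions. The same holds for $t_a^2$ at $\Xi(x)$.

Linearly independent quadruples of null directions form an open dense set. We can therefore choose $a_1,\dots,a_4$ near $a_0$ so that the functions $t^1_{a_k}$ are coordinates near $x$ and the functions $t^2_{a_k}$ are coordinates near $\Xi(x)$. Since $\Xi$ is continuous and $t_a^2\circ\Xi=t_a^1$ near $(x,a_0)$, the map $\Xi$ is a local diffeomorphism at $x$. Moreover, an open subset of the $g_1$-null covectors at $x$ is null for $\Xi^*g_2$. As the light cone is an irreducible quadric, the two metr are proportional at $x$, and the factor is positive by the signature. The time orientation is preserved because the functions $t_a^i$ increase to the future.

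Finally, let $x\in\Vin$. Then $x$ lies in the closure of $\F_1(x)=\F_2(\Xi(x))$, so $\Xi(x)\le x$ in $M_2$. In the same way $\Xi^{-1}(x)\le x$ in $M_1$. The diamonds are causally convex, so $\Xi$ preserves $\le$, and we get $x\le\Xi(x)$. Hence $\Xi(x)=x$.
\end{proof}

\section{Determination of the fields}\label{sec_fields}

We identify $\D_1$ and $\D_2$ by $\Xi$ and call the result $\D$. Then $g_2=\Omega^2g_1$, with $\Omega=1$ in $\Vin$. In dimension four the density $|F_B|^2dV$ is conformally invariant, and up to a divergence
\[
|d_B(\Psi/\Omega)|_{g_2}^2\,dV_{g_2}=\big(|d_B\Psi|_{g_1}^2+\Omega^{-1}(\Box_{g_1}\Omega)|\Psi|^2\big)\,dV_{g_1}.
\]
Multiplying the Higgs field of the second system by $\Omega$ therefore turns it into a system of the form \eqref{lagr} on $(\D,g_1)$, with the potential
\[
\tilde\V_2(x,w)=\Omega^4\V_2(x,w/\Omega)+\frac{\Box_{g_1}\Omega}{2\Omega}|w|^2 .
\]
We make this change and keep the notation $\Psi_2^f$ for the rescaled field. Nothing is altered in $\Vin$. Hence Lemmas \ref{lem_data} and \ref{lem_Lambda} remain valid for sources and observations in $\Vin$, and we can apply Section \ref{sec_int} to both systems with $N=\D$ and $g=g_1$. The vector fields $T_1$ and $T_2$ may differ outside $\Vin$, but \eqref{amp} does not depend on them.

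\subsection{The bundle and the connection}

Let $f$ be small. For a path $\gamma$ joining $x\in\D$ and a point of $\Vin$, define
\[
R_\gamma:(P_1)_x\to(P_2)_x
\]
by transporting along $\gamma$ to $\Vin$ with $B_1^f$, and back with $B_2^f$. This map is $G$-equivariant. We use the same symbol for the maps that it induces on associated bundles.

\begin{proposition}\label{prop_conn}
For each small $f$ there is an isomorphism $R^f:\bar P_1|_\D\to\bar P_2|_\D$ such that $(R^f)^*\bar B_2^f=\bar B_1^f$. It is the identity over $\Vin$, and $R^f(x)=R_\gamma$ for every incoming segment $\gamma$ for $x$.
\end{proposition}

\begin{proof}
Let $\gamma$ be an incoming segment for $x$ with initial velocity $v$. Choose $y\in\mathcal E_1(x)\cap\Vin$ outside $\gamma_v$. This is possible because $\mu(t^1_0(x))\in\Vin$. Let $\beta$ be an optimal segment from $x$ to $y$.

Take $v_n$ as in the proof of Proposition \ref{prop_future}, and form the four rays as in the proof of Lemma \ref{lem_transfer}, with $x_n=x$, $y_n=y$ and $\beta_n=\beta$. The rays, the phases and the transport of the $e_k$ are now the same for both systems. For large $n$, Proposition \ref{prop_int}(ii) applies to both, with the same constant $c$. If the $k$-th wave has the polarization $Y_k$ at $x$ in the first system, then it has the polarization $R_{\gamma_k}Y_k$ in the second. Lemma \ref{lem_Lambda} gives
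\[
\A(Y_1,\dots,Y_4)=\A(R_{\gamma_1}Y_1,\dots,R_{\gamma_4}Y_4).
\]
Let $n\to\infty$. Then $R_{\gamma_k}\to R_\gamma$ for $k\le3$, while $R_{\gamma_4}=R_\beta$. In a frame of $(P_1)_x$, the map $R_\gamma^{-1}R_\beta$ is an element $\mathbf g$ of $G$. Since $\A_\infty$ is $G$-invariant,
\[
\A_\infty(X,X,Y_3,(1-\mathbf g)Y_4)=0\qquad\text{for all }X\in\g,\ Y_3,Y_4\in\WW .
\]
Put $Y=(1-\mathbf g)Y_4$, and take for $Y_3$ in turn the $\g$-component and the $W$-component of $Y$. By \eqref{amplim}, $XY=0$ for all $X$, so $Y$ is $G$-invariant. Then
\[
|Y|^2=\pair{Y_4,Y}-\pair{Y_4,\mathbf g^{-1}Y}=0 .
\]
Thus $\mathbf g\in Z$, that is, $R_\gamma=R_\beta$ on $\bar P_1$.

Given two incoming segments for $x$, one point $y$ serves for both. Hence $R^f(x):=R_\gamma$ is well defined on $\bar P_1$. It is smooth in $x$, because incoming segments can locally be chosen to depend smoothly on $x$. Short segments show that it is the identity over $\Vin$, where $B_1^f=B_2^f$.

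An initial part of an incoming segment is again an incoming segment. So $R^f$ intertwines the two parallel transports along $\gamma$, and the one-form $(R^f)^*\bar B_2^f-\bar B_1^f$ annihilates $\dot\gamma$ at $x$. These tangent vectors fill an open subset of the light cone and span $T_x\D$. The one-form therefore vanishes.
\end{proof}

\subsection{The Higgs field and the potential}

\begin{proof}[Proof of Theorem \ref{main}]
We take $R=R^0$. In view of Propositions \ref{prop_conf} and \ref{prop_conn}, only the claims on $\Phi$ and $\V$ remain.

Fix $x_0\in\D$ and an incoming segment from $z_0$ to $x_0$. As $z_0\ll x_0$ fails, the backward integral curves of $T_1$ and $T_2$ from $x_0$ do not contain $z_0$. Hence there are neighbourhoods $O\subset\Vin$ of $z_0$ and $O'$ of $x_0$ with two properties: the backward integral curves from $O'$ avoid $\overline O$, and every $x\in O'$ has an incoming segment starting in $O$.

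Let $f\in C_0^\infty(O;\mathcal T)$ be small. By Lemma \ref{lem_data}, both pairs $(B_i^f,\Psi_i^f)$ solve the full equations in $O'$. The currents
\[
\mathcal J_i^f=\m(d_{B_i^f}\Psi_i^f,\Psi_i^f)
\]
take values in the orthogonal complement of the Lie algebra of $Z$. The first equation in \eqref{ymh} thus expresses them through $\bar B_i^f$ alone, and Proposition \ref{prop_conn} gives
\begin{equation}\label{currents}
R^f\mathcal J_1^f=\mathcal J_2^f\quad\text{in }O'.
\end{equation}

Let $x\in O'$, let $\gamma$ be an incoming segment from $O$ to $x$, and let $w\in(E_1)_x$. Apply Lemma \ref{lem_beam} at $(B_i^f,\Psi_i^f)$ along $\gamma$, with the polarization $(0,0,w)$ in the first system. We obtain sources $f_h$ supported in $O$. The corresponding linear solutions $(b_i,\phi_i)$ are bounded on $\gamma$ uniformly in $h$, and at $x$
\[
d_{B_1^f}\phi_1=\frac ih\,\alpha\,\zeta\otimes w+O(1),\qquad
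d_{B_2^f}\phi_2=\frac ih\,\alpha\,\zeta\otimes R^fw+O(1).
\]
We differentiate \eqref{currents} at $x$ with respect to $f$ in the direction $f_h$, treating real and imaginary parts separately. Since $R^f(x)=R_\gamma$, its derivative is an integral of $b_1$ and $b_2$ along $\gamma$, and so it is $O(1)$. The terms of order $h^{-1}$ therefore give
\[
\m\big(w,\ \Psi_1^f(x)-(R^f)^{-1}\Psi_2^f(x)\big)=0 .
\]
As $w$ is arbitrary, the second argument is annihilated by $\g$. It vanishes because $W$ has no non-zero invariant vectors. Thus
\begin{equation}\label{higgs}
R^f\Psi_1^f=\Psi_2^f\quad\text{in }O'.
\end{equation}
For $f=0$ this is the claim on $\Phi$, once the rescaling is undone.

By \eqref{higgs}, Proposition \ref{prop_conn} and the second equation in \eqref{ymh}, the gradient of $\V_1(x_0,\cdot)-\tilde\V_2(x_0,\cdot)$ vanishes at $\Psi_1^f(x_0)$ for all small $f$ supported in $O$. At $f=0$ the beams above satisfy $\phi_1(x_0)=\alpha w+O(h)$. For small $h$ their real and imaginary parts span $(E_1)_{x_0}$. So $f\mapsto\Psi_1^f(x_0)$ is a submersion at $0$ on a finite dimensional space of sources, and its image contains a neighbourhood of $\Phi_1(x_0)$. This proves the claim on \eqref{potdiff}.
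\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ym}]
Here $Z=Z(G)$ is finite, and the first claim is Theorem \ref{main}. The lifts of $R(x)$ to equivariant maps $(P_1)_x\to(P_2)_x$ form a covering space of $\D$ with fibre $Z$. If $\D$ is simply connected, this covering has a section. The section intertwines $A_1$ and $A_2$, since $G$ and $G/Z$ have the same Lie algebra.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_iso}]
We have $\Omega^2\scal_{g_2}=\scal_{g_1}-6\Omega^{-1}\Box_{g_1}\Omega$. The function \eqref{potdiff} therefore equals $\frac12\lambda v^2(\Omega^2-1)|w|^2$ plus a term independent of $w$. It is constant on an open subset of $W\ne0$ only if $\Omega=1$.
\end{proof}

\section*{Appendix A: Well-posedness in the temporal gauge}

We prove Lemma \ref{lem_wp} by a standard reduction to first order. Write $B'=B+b$, $\Psi'=\Psi+\phi$ and $f=(f^1,f^2)$. Introduce an $\ad P$-valued two-form $F$ and an $E$-valued one-form $\Pi$ as new unknowns, and consider the system
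\begin{align*}
\iota_T(F_{B'}-F)&=0, & \iota_T(d_{B'}\Psi'-\Pi)&=0,\\
\iota_Td_{B'}F&=0, & \pi\big(d_{B'}^*F+\m(\Pi,\Psi')\big)&=f^1,\tag{A.1}\\
\iota_T(d_{B'}\Pi-F\Psi')&=0, & d_{B'}^*\Pi+\nabla_w\V(x,\Psi')&=f^2 .
\end{align*}
Take an orthonormal frame whose timelike vector is proportional to $T$, and split $F$ into its electric and magnetic parts $\mathbf E$ and $\mathbf H$. Since $b(T)=0$, the principal parts of the six equations are, up to non-vanishing factors,
\[
\nabla_0b,\quad\nabla_0\phi,\quad\nabla_0\mathbf H+\curl\mathbf E,\quad\nabla_0\mathbf E-\curl\mathbf H,\quad
\nabla_0\Pi_k-\nabla_k\Pi_0,\quad\nabla_0\Pi_0-\sum_{k=1}^3\nabla_k\Pi_k .
\]
The other terms are smooth functions of the undifferentiated unknowns. The symbol at $(\zeta_0,\zeta')$ is symmetric, and its eigenvalues are $\zeta_0$ and $\zeta_0\pm|\zeta'|$. So it is definite at timelike covectors, and (A.1) is a semilinear symmetric hyperbolic system on $(N,g)$.

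A solution of $\PP(u)=f$ gives a solution of (A.1) with $F=F_{B'}$ and $\Pi=d_{B'}\Psi'$. Conversely, consider a solution of (A.1) that equals $(0,0,F_B,d_B\Psi)$ outside $J^+(K)$. The form $\Gamma=F_{B'}-F$ satisfies $\iota_T\Gamma=0$ and, by the Bianchi identity, $\iota_Td_{B'}\Gamma=0$. Thus $(\iota_Td_{B'}+d_{B'}\iota_T)\Gamma=0$, which is a linear homogeneous ordinary differential equation along $T$. Each backward integral curve leaves $J^+(K)$, so $\Gamma=0$. The same argument then gives $\Pi=d_{B'}\Psi'$. Hence (A.1) is equivalent to $\PP(u)=f$. Linearizing these steps shows that $Lu=f$ is equivalent to the linearization of (A.1), for both retarded and advanced solutions.

A linear symmetric hyperbolic system on a globally hyperbolic spacetime has unique smooth retarded and advanced solutions. They propagate inside the light cones and depend continuously on the source \cite[Sec.\ 5]{Bar}. This gives (i), where the local form of the estimate follows by cutting off $f$. The difference of two solutions of (A.1) solves a linear homogeneous system of the same type, and this gives (ii).

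For (iii), take a smooth Cauchy temporal function $t$, see \cite{BS}, and a slab $t_0<t<t_1$ containing $K\cup K'$. The set $J^+(K)\cap\{t\le t_1\}$ is compact. On this slab, the energy estimates and the contraction principle in $H^3$ of the slices give a solution supported in $J^+(\supp f)$ for small $f$. It is smooth by persistence of regularity for bounded solutions of semilinear systems \cite[Ch.\ 16]{Taylor}. The implicit function theorem, applied in each Sobolev space, gives the smooth dependence on $f$. \qed

\end{document}
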